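\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,theorem}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[section]
\newtheorem{lemma}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
\numberwithin{equation}{section}
\newcommand{\pf}[1][Proof.]{\noindent{\it #1} }
\newcommand{\qed}{\nobreak\hfill$\blacksquare$\medskip}
\def\C{\mathbb C}\def\E{\mathbb E}\def\N{\mathbb N}\def\R{\mathbb R}
\def\CA{\mathcal A}\def\CB{\mathcal B}\def\CD{\mathcal D}\def\CE{\mathcal E}
\def\CH{\mathcal H}\def\CN{\mathcal N}\def\CR{\mathcal R}\def\CT{\mathcal T}
\def\GG{\mathsf G}\def\eps{\varepsilon}
\def\tr{{\rm tr}}\def\Tr{{\rm Tr}}\def\diag{{\rm diag}}
\def\<{\langle}\def\>{\rangle}

\begin{document}

\title{Non-commutative Polynomials of\\ Random Surface Group Representations.\\ The Unitary, Orthogonal and Symplectic Cases.}
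\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
By the work of Haagerup and Thorbj\o rnsen, Schultz, and Collins and Male, the norm of a non-commutative polynomial in independent Gaussian or Haar matrices converges to its free limit. We prove the corresponding theorem for matrices bound by the relation $[A_1,B_1]\cdots[A_g,B_g]=1$. If $\rho_N$ is a representation of a closed surface group $\Gamma$ of genus $g\geq2$ in $U(N)$, $SU(N)$, $SO(N)$ or $Sp(N)$, drawn from the Atiyah--Bott--Goldman measure, then almost surely
\[
\lim_{N\to\infty}\|p(\rho_N)\|=\|p\|_{C^*_{\rm red}(\Gamma)}\qquad(p\in\C[\Gamma]).
\]
Consequently, a random flat bundle of large rank on a closed hyperbolic surface has an asymptotically optimal spectral gap. The proof rests on a general criterion that excludes outlying eigenvalues when all of the randomness sits in independent diagonal entries.
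\end{abstract}

\section{Introduction.}

Fix $g\geq 2$, and let
\[
\Gamma=\<a_1,b_1,\ldots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\>.
\]
We write $\lambda$ for the left regular representation of a group, $\tau$ for its canonical trace, and $\tr$ for the normalized trace of a matrix. For a polynomial $p=\sum_wp_w\otimes w\in M_k(\C)\otimes\C[\Gamma]$ and a unitary representation $\rho$, put $p(\rho)=\sum_wp_w\otimes\rho(w)$. Our random matrices are defined as follows.
\begin{itemize}
\item[(i)] $\GG_N$ is one of the groups $U(N)$, $SU(N)$, $SO(N)$ and $Sp(N)\subseteq U(2N)$. Its commutator subgroup is $\GG_N'$, and $H_t$ is the heat kernel of $\GG_N'$.
\item[(ii)] $\mu_N$ is Haar measure on $\GG_N^{2g}$ conditioned on the surface relation. That is, $\mu_N$ is the weak limit, as $t\to0$, of the probability measures proportional to
\[
H_t([A_1,B_1]\cdots[A_g,B_g])\,dA_1\,dB_1\cdots dA_g\,dB_g .
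\]
\end{itemize}
The existence of the limit is recalled in Section~5. It is a measure on ${\rm Hom}(\Gamma,\GG_N)$, and modulo conjugation it is the normalized symplectic volume of Atiyah, Bott and Goldman (cf.\ \cite{Wi,Se}).

When no relation is imposed, norms are well understood. Haagerup and Thorbj\o rnsen \cite{HT} treated the GUE, and Schultz \cite{Sc} treated the GOE and the GSE. From these results Collins and Male deduced

\medskip\noindent{\bf Theorem.} \cite{CM} {\sl Let $\rho_N$ map the generators of a free group to independent Haar matrices from $U(N)$, $O(N)$ or $Sp(N)$. Then almost surely $\|p(\rho_N)\|\to\|p(\lambda)\|$ for every polynomial $p$.}

\medskip
This property is called {\it strong convergence}. Carrying it beyond free groups is one of the main themes of the subject; see the surveys \cite{Ma3,vH}. For surface groups, Louder and Magee \cite{LM} constructed strongly convergent representations that factor through free groups. Magee, Puder and van Handel \cite{MPH} proved that uniformly random {\it permutation} representations converge strongly. For the measure $\mu_N$, Magee \cite{Ma1,Ma2} determined the large $N$ behaviour of expected traces in $SU(N)$. To our knowledge, convergence of norms has not been proved for any of the groups in (i). We prove it for all of them.

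\medskip\noindent{\bf Theorem A.} {\sl For each $N$, let $\rho_N$ be a random representation with law $\mu_N$. Then almost surely, for all $k\in\N$, $p\in M_k(\C)\otimes\C[\Gamma]$ and $w\in\Gamma$,
\[
\lim_{N\to\infty}\|p(\rho_N)\|=\|p(\lambda)\|,\qquad \lim_{N\to\infty}\tr\,\rho_N(w)=\tau(w).
\]}

\noindent{\bf Corollary.} {\sl Fix a closed hyperbolic surface with fundamental group $\Gamma$. The smallest eigenvalue of the Laplacian on the flat bundle with holonomy $\rho_N$ converges almost surely to $\frac14$.}

\medskip
The passage from strong convergence to spectral gaps goes back to Hide and Magee \cite{HM}. For unitary bundles on non-compact surfaces, where the group is free, see \cite{Za}.

Our proof computes no expected traces under $\mu_N$. We cut the surface along a separating curve $c$. On each side the group is free, and the theory of Haar matrices applies. The two sides are glued by an element of the maximal torus containing $\rho_N(c)$, which is Goldman's twist \cite{Go}. The interaction of the two sides must therefore be controlled with at most $N$ random phases. Each phase contributes a term of norm of order one, so the inequalities of \cite{BBH,BH}, which need small summands, do not locate the edge of the spectrum. We replace them by the following result.

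Let $\CH=\CH_1\oplus\cdots\oplus\CH_n$ with $\dim\CH_i\leq k$. We denote the blocks of an operator $M$ by $M_{ij}$. The word {\it diagonal} means block diagonal, and $\diag(M)$ is the diagonal part of $M$.

\medskip\noindent{\bf Theorem B.} {\sl Let $0<\kappa<1$. Let $A$ be a deterministic self-adjoint operator on $\CH$, and let $V$ be a random self-adjoint diagonal operator with independent blocks. Suppose that for each $\eta\in[0,1]$ there are deterministic diagonal operators $\omega=\omega(\eta)$, $G=G(\eta)$ and $B=B(\eta)$ such that, with
\[
W=V+\eta-\omega,\qquad X=(A+\omega)^{-1}-G,\qquad T=G^{-1}-G^{-1}(G^{-1}+W)^{-1}G^{-1},
\]
the following conditions hold:
\begin{itemize}
\item[\rm(B1)] $A+\omega$, $G$, $B$ and $G^{-1}+W$ lie between $\kappa$ and $\kappa^{-1}$, and $\omega(\eta)-\eta$ is non-decreasing in $\eta$;
\item[\rm(B2)] $\E\{T\}=0$;
\item[\rm(B3)] $\E\{T\,\diag(XBX)\,T\}\leq(1-\kappa)B$;
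\item[\rm(B4)] $\|X_{ij}\|\leq\exp(-(\log\log n)^5)$ for all $i,j$.
\end{itemize}
Then, for $n\geq n_0(\kappa,k)$,
\[
P\Big(A+V\geq-\frac2{\log n}\Big)\geq1-\frac1{n^2}.
\]}

Condition (B2) is our master equation. Physicists know it as the coherent potential approximation, and its link with freeness is due to Neu and Speicher \cite{NS}. Condition (B3) says that its solution is stable. We shall see that free probability supplies (B1)--(B3), so the essential hypothesis is the delocalization (B4). To prove Theorem~B we replace the blocks of $\omega$ by those of $V+\eta$ one at a time, in random order, and follow a barrier potential. Potentials of this kind originate in \cite{BSS}, and were used with random summands in \cite{SV}.

A second application shows that independent diagonal entries alone produce strong freeness.

\medskip\noindent{\bf Theorem C.} {\sl Let $D_N$ and $D_N'$ be independent $N\times N$ diagonal matrices whose entries are i.i.d.\ with compactly supported laws $\nu$ and $\nu'$ on $\R$, respectively. Let $F_N$ be a deterministic unitary whose entries have modulus at most $\exp(-(\log\log N)^6)$, for instance a Fourier matrix or a normalized Hadamard matrix. Let $d,d'$ be free with distributions $\nu,\nu'$ with respect to a faithful trace. Then almost surely
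\[
\lim_{N\to\infty}\|p(D_N,F_ND_N'F_N^*)\|=\|p(d,d')\|
\]
for every polynomial $p$ in two non-commuting variables.}

\medskip
For convergence of moments in such models, see \cite{AF,Kun} and the references there.

Section~2 derives the master equation in the limit algebra. Sections~3 and~4 prove Theorem~B. Sections~5 to~7 prove Theorem~A and the Corollary, and Section~8 proves Theorem~C. The letter $C$ denotes a constant that does not depend on $n$, $N$ or $\eta$, and that may change from line to line.

\section{Master equation and linearization.}

In this section all von Neumann algebras carry a faithful normal tracial state, and conditional expectations preserve it.

\begin{thm}{\bf (Master equation)}\label{master}
Let $\CA_1$ and $\CA_2$ be free with amalgamation over $\CB$, and let $E_1,E_2,E$ be the expectations onto these three algebras. Let $a\in\CA_1$ and $v\in\CA_2$ be self-adjoint, with $a+v$ positive and invertible. For $\eta\in[0,1]$ put
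\[
R=(a+v+\eta)^{-1},\quad G=E(R),\quad x=E_1(R)-G,\quad\omega=E_1(R)^{-1}-a,\quad B=\frac{d\omega}{d\eta},
\]
and $W=v+\eta-\omega$. Then $\omega,B\in\CB$ and $B\geq1$. There is a $\kappa>0$ such that $a+\omega$, $G$, $B$ and $G^{-1}+W$ lie between $\kappa$ and $\kappa^{-1}$ for all $\eta$. Moreover, $t=G^{-1}-G^{-1}(G^{-1}+W)^{-1}G^{-1}$ satisfies
\begin{equation}\label{meq}
E(t)=0,\qquad E\big(t\,E(xBx)\,t\big)\leq B-1.
\end{equation}
\end{thm}

\pf Voiculescu's subordination theorem \cite[Theorem~3.8]{Vo} states that for non-real $z$, the element $E_1((a+v+z)^{-1})$ has the form $(a+b)^{-1}$ with $b\in\CB$. Letting $z\to\eta$ gives $\omega\in\CB$. In the same way, $E_2(R)=(v+\tilde\omega)^{-1}$ with $\tilde\omega\in\CB$.

We have $E(aR)=1-\omega G$ and $E(vR)=1-\tilde\omega G$. Applying $E$ to $(a+v+\eta)R=1$ therefore gives $\omega+\tilde\omega-\eta=G^{-1}$, that is,
\[
(G^{-1}+W)^{-1}=E_2(R).
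\]
Furthermore, $B=E_1(R)^{-1}E_1(R^2)E_1(R)^{-1}$, which is at least $1$ by the Kadison--Schwarz inequality. The bounds follow from these formulas. Since $E_2(R)=G-GtG$, we also get $E(t)=0$.

Put $Y=E(xBx)$. Differentiating $G=E((a+\omega)^{-1})$ gives $-G'=GBG+Y$. Hence $(G^{-1}+W)'=1+G^{-1}YG^{-1}$. Differentiating $G=E((G^{-1}+W)^{-1})$ now gives
\begin{align*}
GBG+Y&=E\big((G-GtG)(1+G^{-1}YG^{-1})(G-GtG)\big)\\
&=G^2+Y+G\,E\big(t(G^2+Y)t\big)\,G.
\end{align*}
Thus $B=1+E(t(G^2+Y)t)$, which proves (\ref{meq}). \qed

\begin{lemma}\label{double}
Let $\CN_1,\CN_2\subseteq\CN$ be free over $\CN_0$. In $M_2(M_k(\C)\otimes\CN)$ consider
\[
\CD=(M_k(\C)\otimes\CN_1)\oplus(M_k(\C)\otimes\CN_2),\qquad\CE=M_2(M_k(\C)\otimes\CN_0),\qquad\CB=\CD\cap\CE.
\]
Then $\CD$ and $\CE$ are free over $\CB$. If $s_j\in M_k(\C)\otimes\CN_j$ are self-adjoint, $s_1+s_2\geq0$ and $\eps>0$, then for large $\sigma>0$ the element
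\begin{equation}\label{h}
h=\begin{pmatrix}s_1+\eps+\sigma&0\\0&s_2+\sigma\end{pmatrix}+\begin{pmatrix}0&-\sigma\\-\sigma&0\end{pmatrix}
\end{equation}
is positive and invertible.
\end{lemma}

\pf Centered elements of $\CE$ are off-diagonal. If an alternating product of centered elements has a factor from $\CD$, its entries are therefore alternating products of centered elements of $M_k(\C)\otimes\CN_1$ and $M_k(\C)\otimes\CN_2$. This proves freeness. The quadratic form of $h$ at $(\xi,\zeta)$ is at least
\[
\eps\|\xi\|^2-2\|s_2\|\,\|\xi\|\,\|\xi-\zeta\|+(\sigma-\|s_2\|)\|\xi-\zeta\|^2,
\]
which proves the second assertion. \qed

We also need an effective version of Pisier's linearization for unitaries \cite{Pi}. A {\it pencil} is a self-adjoint polynomial of degree at most one, with matrix coefficients, in $r$ unitaries and their adjoints. A {\it subtree} is a finite non-empty set of reduced words that is closed under deletion of the first letter.

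\begin{lemma}\label{lin}
Let $p=\sum_{w\in\CT}p_w\otimes w$, where $\CT$ is a subtree, $p_w\in M_k(\C)$ and $\sum_w\|p_w\|\leq1$. Let $K\geq|\CT|$ and $0\leq\beta\leq2$. There is a pencil $Q$ with coefficients of size $k(|\CT|+1)$ such that for every $r$-tuple $u$ of unitaries:
\begin{itemize}
\item[\rm(i)] $Q(u)\leq4rK+3$;
\item[\rm(ii)] if $\beta\geq\|p(u)\|+|\CT|/K$, then $Q(u)\geq0$;
\item[\rm(iii)] if $Q(u)\geq-\eps$ with $\eps\geq 0$, then $\|p(u)\|\leq\beta+\eps|\CT|$.
\end{itemize}
\end{lemma}

\pf For vectors $(\xi_w)_{w\in\CT}$ and $\zeta$, put $\Lambda^2=\sum\|\xi_{sw}-u_s\xi_w\|^2$, where the sum runs over the reduced words $sw\in\CT$ with first letter $s$. Let $Q(u)$ have the quadratic form
\[
K\Lambda^2+\beta(\|\xi_1\|^2+\|\zeta\|^2)-2\,{\rm Re}\sum_w\<p_w\xi_w,\zeta\>.
\]
The vertices of $\CT$ have degree at most $2r$, which gives (i). Since $\|\xi_w-u_w\xi_1\|\leq|\CT|^{1/2}\Lambda$, the last term has modulus at most
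\[
2\|p(u)\|\,\|\xi_1\|\,\|\zeta\|+K\Lambda^2+|\CT|K^{-1}\|\zeta\|^2.
\]
This gives (ii). For (iii), take $\xi_w=u_w\xi$ with $\xi$ and $\zeta$ unit vectors. \qed

\section{Estimation of the resolvent at one block.}

Put $q=\lceil\log n\rceil$. Let $\xi_1,\ldots,\xi_n$ be independent random variables, and let $\mu>0$. A {\it word of length $m$} is a product
\[
M=X_0D_1X_1\cdots D_mX_m
\]
of contractions on $\CH$ of the following kind. Each $D_r$ is diagonal, and its $i$-th block is a function of $\xi_i$ with mean zero. Each $X_r$ is deterministic and satisfies $\|(X_r)_{ij}\|\leq\mu$ for all $i,j$. We allow one {\it exceptional} factor $X_r$, for which this bound is required only when $i=j$.

\begin{lemma}\label{words}
Let $n\geq3$. There is a constant $C=C(k)$ such that for every word of length $m\geq1$ and all $i,j$,
\[
\big(\E\{\|M_{ij}\|^q\}\big)^{1/q}\leq(C^mq)^m\mu.
\]
\end{lemma}

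\pf Let $\Lambda_m$ be the supremum of the left-hand side over all words of length at most $m$ and all $i,j$, omitting only the off-diagonal blocks of an exceptional word of length $0$. Then $\Lambda_0\leq\mu$. We show that $\Lambda_m\leq C^mq\,\Lambda_{m-1}$.

Write $M^{r,s}=X_rD_{r+1}\cdots X_s$. Let $M^{(l)}$ be $M$ with $\xi_l$ replaced by an independent copy. This changes each $D_r$ by an operator of norm at most $2$ that is supported on block $l$. Expanding, and sorting the terms by their first and last changed factor, we get
\begin{equation}\label{resample}
\|(M^{(l)}-M)_{ij}\|\leq3^m\sum_{0\leq r<s\leq m}\|(M^{0,r})_{il}\|\,\|(M^{s,m})_{lj}\|.
\end{equation}
At least one of $M^{0,r}$ and $M^{s,m}$ has no exceptional factor. For that one, the maximum over $l$ has $L^q$-norm at most $n^{1/q}\Lambda_{m-1}\leq e\Lambda_{m-1}$. For the other, the sum over $l$ of the squared norms is at most $k$, since it is a contraction.

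By \cite[Theorem~2]{BBLM}, every real function $Z$ of independent variables satisfies
\[
\|Z-\E Z\|_{L^q}\leq C\sqrt q\,\Big\|\Big(\sum_l(Z^{(l)}-Z)^2\Big)^{1/2}\Big\|_{L^q}.
\]
Applied to the real and imaginary parts of the entries of $M_{ij}$, this bounds the $L^q$-norm of $M_{ij}-\E\{M_{ij}\}$ by $C^m\sqrt q\,\Lambda_{m-1}$.

It remains to bound the mean. Put $F=M^{1,m}$. The block $(D_1)_{ll}$ is centered and independent of $F^{(l)}$, so
\[
\E\{M_{ij}\}=\sum_l(X_0)_{il}\,\E\{(D_1)_{ll}(F-F^{(l)})_{lj}\}.
\]
By (\ref{resample}) for $F$ and the Cauchy--Schwarz inequality in $l$, this has norm at most
\[
3^mk\sum_{1\leq r<s\leq m}\E\big\{\max_l\|(M^{1,r})_{ll}\|\big\}\leq C^m\Lambda_{m-1}.
\]
Only diagonal blocks occur here, so the exceptional factor is allowed. \qed

For the rest of this section and in Section~4 we assume the hypotheses of Theorem~B, and $n$ is large. Let $\iota_i:\CH_i\to\CH$ be the inclusion. For $S\subseteq\{1,\ldots,n\}$, let $W_S$ and $T_S$ be $W$ and $T$ with the blocks outside $S$ set to zero. Put
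\[
K(S,\eta)=A+\omega+W_S.
\]
Thus $K(\emptyset,\eta)=A+\omega$ and $K(\{1,\ldots,n\},\eta)=A+V+\eta$. By (B1), the norms of $W$, $X$ and $T$ are at most $C$. Note also that $T=(1+WG)^{-1}W$.

\begin{prop}\label{local}
Fix $\eta$, $S$ and $i\notin S$. With probability at least $1-n^{-9}$, there is an operator $y:\CH_i\to\CH$ such that
\[
\|y\|\leq C,\qquad\|\iota_i^*y-G_{ii}\|\leq(\log n)^{-20},\qquad\|K(S,\eta)y-\iota_i\|\leq(\log n)^{-20}.
\]
This event depends only on the blocks $V_{jj}$ with $j\in S$.
\end{prop}

\pf Let $L=\lceil(\log\log n)^2\rceil$ and $\mu'=\exp(-\frac12(\log\log n)^5)$. Consider a word of length at most $2L$, with $\mu$ as in (B4), whose factors have norm at most $C$ instead of $1$. By Lemma~\ref{words} and Markov's inequality, its $(i,i)$ block has norm at most $\mu'$ outside an event of probability $n^{-10}$. We use $O(L^2)$ such words below, and we assume that all of these bounds hold. The factor $T_S$ is centered by (B2).

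Put
\[
u=\sum_{m=0}^{L-1}(-T_SX)^m\iota_i,\qquad y=(A+\omega)^{-1}u=(G+X)u.
\]
Since $(1+W_SG)T_S=W_S$ and $i\notin S$,
\begin{equation}\label{resid}
K(S,\eta)y=(1+W_SG)(1+T_SX)u=\iota_i-(1+W_SG)(-T_SX)^L\iota_i.
\end{equation}
Moreover, $\iota_i^*T_S=0$, so
\[
\iota_i^*y-G_{ii}=\sum_{m<L}(-1)^m\big(X(T_SX)^m\big)_{ii}.
\]
This has norm at most $L\mu'$.

We next estimate $(T_SX)^m\iota_i$. On diagonal operators define the positive maps
\[
\alpha(Y)=\diag(XYX),\qquad\beta(Y)=\E\{T_SYT_S\}.
\]
By (B3), $\beta\alpha(B)\leq(1-\kappa)B$. Since $(\alpha\beta)^m=\alpha(\beta\alpha)^{m-1}\beta$, it follows that
\[
\|(\alpha\beta)^m(1)\|\leq C(1-\kappa)^m.
\]
For deterministic diagonal $Y$ with $\|Y\|\leq C$, let $N_m(Y)=((XT_S)^mY(T_SX)^m)_{ii}$. Write
\[
T_SYT_S=\beta(Y)+D,\qquad X\beta(Y)X=\alpha\beta(Y)+X'.
\]
Here $D$ is diagonal and centered, while $X'$ is deterministic with zero diagonal. Then $N_m(Y)-N_{m-1}(\alpha\beta(Y))$ is the $(i,i)$ block of
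\[
(XT_S)^{m-1}XDX(T_SX)^{m-1}+(XT_S)^{m-1}X'(T_SX)^{m-1}.
\]
Both terms are words, and $X'$ is the exceptional factor of the second. Iterating from $Y=1$ gives
\[
\|(T_SX)^m\iota_i\|^2=\|N_m(1)\|\leq C(1-\kappa)^m+2m\mu'\qquad(m\leq L).
\]
Hence $\|y\|\leq C$. By (\ref{resid}), $\|K(S,\eta)y-\iota_i\|\leq C((1-\kappa)^L+L\mu')^{1/2}$, which is eventually smaller than any fixed power of $1/\log n$. \qed

\section{The spectrum of $A+V$.}

We first compute the effect of inserting one block.

\begin{lemma}\label{step}
Fix $\eta$, $S$ and $i\notin S$, and condition on the blocks $V_{jj}$ with $j\in S$. Suppose that the conclusion of Proposition~\ref{local} holds, and that $K=K(S,\eta)\geq(\log n)^{-4}$. Put $R=K^{-1}$ and $K_+=K(S\cup\{i\},\eta)$. Then $K_+>0$, and
\[
\E\{\Tr(K_+^{-q})\}\leq\Tr(R^q)+\Tr(\iota_i^*f(R)\iota_i),
\]
where
\[
f(x)=q(\log n)^{-15}x^{q+1}+C_1^2q^2x^2(x+C_1)^{q-2}
\]
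and $C_1\geq1$ depends only on $\kappa$ and $k$.
\end{lemma}

\pf Write $\iota=\iota_i$. We have $\|R\iota-y\|\leq(\log n)^{-16}$. Consequently
\[
\|R\iota\|\leq C,\qquad\|R_{ii}-G_{ii}\|\leq2(\log n)^{-16}.
\]
By (B1), $R_{ii}^{-1}+W_{ii}\geq\kappa/2$ whatever the value of $V_{ii}$. Therefore $K_+=K+\iota W_{ii}\iota^*$ is positive definite, and
\[
K_+^{-1}=R-R\iota\,\tilde T\,\iota^*R,\qquad\tilde T=R_{ii}^{-1}-R_{ii}^{-1}(R_{ii}^{-1}+W_{ii})^{-1}R_{ii}^{-1}.
\]
Here $\|\tilde T-T_{ii}\|\leq C(\log n)^{-16}$. Thus $\|\tilde T\|\leq C$, and $\|\E\{\tilde T\}\|\leq(\log n)^{-15}$ by (B2).

Let $M_l=\Tr(\iota^*R^l\iota)$. These are the moments of a positive measure on $(0,\infty)$. Hence $M_lM_{l'}\leq M_2M_{l+l'-2}$ for $l,l'\geq2$. Also $M_2\leq C$.

Expand $\Tr(K_+^{-q})$ in powers of $\tilde T$. The linear term is $-q\Tr(\tilde T\iota^*R^{q+1}\iota)$, and its mean is at most $q(\log n)^{-15}M_{q+1}$. For $j\geq2$ there are $\binom qj$ terms of degree $j$. Up to sign, each is the trace over $\CH_i$ of a product of $j$ factors $\tilde T\iota^*R^{l_s}\iota$, where $l_s\geq2$ and $\sum_sl_s=q+j$. Its modulus is at most
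\[
kC^j\prod_sM_{l_s}\leq kC^jM_2^{j-1}M_{q-j+2}\leq C_1^jM_{q-j+2}.
\]
Summing over $j$, and using $\binom qj\leq q^2\binom{q-2}{j-2}$, proves the lemma. \qed

\pf[Proof of Theorem B.] Order $\{1,\ldots,n\}$ uniformly at random, independently of $V$, and let $S_m$ consist of the first $m$ indices. Let $\mathcal F_m$ be generated by these indices and their blocks of $V$. Put
\[
\delta=(\log n)^{-2},\qquad x_0=2eC_1^2q/\delta,\qquad\eta_0=0,\qquad\eta_{m+1}=\eta_m+\frac\delta{n-m}.
\]
Then $\eta_n\leq\delta(1+\log n)\leq2/\log n$. Put $K_m=K(S_m,\eta_m)$ and $\Phi_m=\Tr(K_m^{-q})$.

Let $\theta$ be the first $m<n$ at which either $\Phi_m>(e^5x_0)^q$, or the conclusion of Proposition~\ref{local} fails for $\eta_{m+1}$, $S_m$ and some $i\notin S_m$. Set $\theta=n$ if there is no such $m$. This is a stopping time. The induction below shows that $K_m>0$ for all $m\leq\theta$, starting from $K_0\geq\kappa$.

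Suppose that $m<\theta$. Then $K_m\geq(e^5x_0)^{-1}\geq(\log n)^{-4}$. By the monotonicity in (B1),
\[
K:=K(S_m,\eta_{m+1})\geq K_m+\frac\delta{n-m}.
\]
With $R=K^{-1}$, convexity of $x\mapsto x^{-q}$ gives
\[
\Tr(R^q)\leq\Phi_m-\frac{q\delta}{n-m}\Tr(R^{q+1}).
\]
Lemma~\ref{step} applies to each of the $n-m$ possible next indices, and in particular $K_{m+1}>0$. We average over the next index. Since $f\geq0$, we obtain
\[
\E\{\Phi_{m+1}\mid\mathcal F_m\}\leq\Phi_m+\frac1{n-m}\Tr\big(f(R)-q\delta R^{q+1}\big).
\]
For $x\geq x_0$ we have $(x+C_1)^{q-2}\leq ex^{q-2}$, and so $f(x)\leq q\delta x^{q+1}$. For $0<x\leq x_0$ we have $f(x)-q\delta x^{q+1}\leq eC_1^2q^2x_0^q$. As $\dim\CH\leq kn$, it follows that
\[
\E\{\Phi_\theta\}\leq kn\kappa^{-q}+(1+\log n)\,kn\,eC_1^2q^2x_0^q\leq n^2x_0^q.
\]
By Markov's inequality, stopping for the first reason has probability at most $n^2e^{-5q}\leq n^{-3}$. Conditioning on the order and using Proposition~\ref{local}, stopping for the second reason has probability at most $n^{-7}$. When $\theta=n$, we have $A+V+\eta_n=K_n>0$. \qed

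\section{Estimates on the two sides of a separating curve.}

In Sections~5 and~6, $\GG_N$ is $U(N)$, $SO(N)$ or $Sp(N)$, and $N$ is large. The group $SU(N)$ is handled in Section~7. Let $\Gamma_1$ be the free group on $a_1,b_1$, and let $\Gamma_2$ be the free group on the remaining generators. Put
\[
c_1=[a_1,b_1],\qquad c_2=([a_2,b_2]\cdots[a_g,b_g])^{-1}.
\]
Both words are cyclically reduced, and neither is a proper power. The group $\Gamma$ is the free product of $\Gamma_1$ and $\Gamma_2$, amalgamated over $\Gamma_0=\<c\>$, where $c=c_1=c_2$.

For a representation $\rho$ of $\Gamma$ and a unitary $D$ that commutes with $\rho(c)$, the {\it twist} $\rho^D$ is the representation equal to $\rho$ on $\Gamma_1$ and to $D\rho(\cdot)D^*$ on $\Gamma_2$.

\begin{lemma}\label{measure}
The limit $\mu_N$ exists. If $\rho$ has law $\mu_N$, the following hold.
\begin{itemize}
\item[\rm(i)] For $j=1,2$ and every Borel set $\Omega\subseteq{\rm Hom}(\Gamma_j,\GG_N)$,
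\[
P(\rho|_{\Gamma_j}\in\Omega)\leq9\,{\rm Haar}(\Omega)^{1/6}.
\]
\item[\rm(ii)] Almost surely, $\rho(c)$ lies in a unique maximal torus of $\GG_N$. If, given $\rho$, the matrix $D$ is uniformly distributed in this torus, then $\rho^D$ has law $\mu_N$.
\end{itemize}
\end{lemma}

\pf By the formula of Frobenius, a product of $m$ commutators of independent Haar matrices has the density $f_m=\sum_\pi d_\pi^{1-2m}\chi_\pi$ on $\GG_N'$. Here $\pi$ runs over the irreducible representations of $\GG_N'$, with dimensions $d_\pi$ and characters $\chi_\pi$. A compact simple Lie group has at most $d$ irreducible representations of dimension at most $d$ \cite{GLM}. The Hausdorff--Young inequality \cite{Ku} therefore gives
\[
\|f_m\|_{5/2}\leq\Big(\sum_\pi d_\pi^{2-10m/3}\Big)^{3/5}\leq\Big(\sum_{d\geq1}d^{-4/3}\Big)^{3/5}\leq3.
\]

Test the measures defining $\mu_N$ against a product of continuous functions of $\rho|_{\Gamma_1}$ and $\rho|_{\Gamma_2}$. Since convolution with $H_t$ tends strongly to the identity on $L^2(\GG_N')$, the limit exists and has the following description. The matrix $\Theta=\rho(c)$ has density $f_1f_{g-1}/Z$, where $Z=\sum_\pi d_\pi^{2-2g}\geq1$. Given $\Theta$, the two restrictions are independent, and each has the Haar law conditioned on $\rho(c_j)=\Theta$.

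Let $\phi$ be the density of the image of Haar measure restricted to $\Omega$ under evaluation at $c_j$. Then $\|\phi\|_1={\rm Haar}(\Omega)$ and $\|\phi\|_{5/2}\leq3$. By the description above, the probability in (i) is at most
\[
3\|\phi\|_2\leq3\|\phi\|_1^{1/6}\|\phi\|_{5/2}^{5/6}\leq9\,{\rm Haar}(\Omega)^{1/6}.
\]

The law of $\Theta$ is absolutely continuous, so $\Theta$ is almost surely regular. A Haar representation of $\Gamma_2$ can be written as $U\rho_0(\cdot)U^*$, where $\rho_0$ and $U$ are independent and Haar distributed. Twisting replaces $U$ by $UD_0$, with $D_0$ uniform in the torus of $\rho_0(c_2)$. This preserves the joint law of $U$ and $\rho_0$, and it does not change the image of $c_2$. Hence it preserves almost every conditional law, which proves (ii). \qed

The next lemma is a form of the averaging argument of Powers \cite{Po}. Let $\ell$ be the length of $c_j$.

\begin{lemma}\label{powers}
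For $w\in\Gamma_j\setminus\Gamma_0$, $m\in\N$ and $|\zeta|=1$, the element $p_\zeta=\frac1m\sum_{s=0}^{m-1}\zeta^sc^swc^{-s}$ satisfies
\[
\|p_\zeta(\lambda)\|\leq2\Big(\frac{2|w|+2\ell+1}m\Big)^{1/2}.
\]
\end{lemma}

\pf Let $\mathcal L$ be the axis of $c$ in the Cayley tree of $\Gamma_j$. It passes through $1$. The segment $\mathcal L\cap w\mathcal L$ has length less than $\ell$. Indeed, otherwise $c$ and one of $wc^{\pm1}w^{-1}$ would agree on a vertex. They would then be equal, and this forces $w\in\<c\>$.

Let $I$ be the set of vertices whose nearest point on $\mathcal L$ is within distance $|w|+\ell$ of $1$. Suppose that $y\notin I$ and $wy\notin I$. The geodesics $[1,wy]$ and $[w,wy]$ begin with segments of $\mathcal L$ and $w\mathcal L$, respectively, of length greater than $|w|+\ell$. They merge at a point within distance $|w|$ of both $1$ and $w$. This gives an overlap longer than $\ell$, which is impossible.

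Thus, if $Q$ is the projection onto $\ell^2(I)$, then $\lambda(w)=Q\lambda(w)+(1-Q)\lambda(w)Q$. The projections $Q_s=\lambda(c^s)Q\lambda(c^{-s})$ satisfy $\sum_sQ_s\leq2|w|+2\ell+1$. Finally, for any contractions $y_s$, both $\sum_{s<m}Q_sy_s$ and $\sum_{s<m}y_sQ_s$ have norm at most $(m\|\sum_sQ_s\|)^{1/2}$. \qed

We need one result on independent Haar matrices.

\begin{thm}{\rm\cite[Theorem~1.5, in degree one]{CGH}}\label{cgh}
Let $U$ be an $r$-tuple of independent Haar matrices in $U(N)$, $O(N)$ or $Sp(N)$. There is a constant $c_r>0$ with the following property. Let $1/(c_r\sqrt N)\leq\eps\leq1$, and put $\gamma=c_rN\eps^2/\log^2(N\eps^2)$. Then every polynomial $p$ of degree one, with coefficients of size at most $e^\gamma$, satisfies
\[
P\big(\|p(U)\|\geq(1+\eps)\|p(\lambda)\|\big)\leq\frac N{c_r\eps}e^{-\gamma}.
\]
\end{thm}

Conditioning on the determinants shows that the same holds for $SO(N)$, with an extra factor $2^r$ on the right.

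\begin{prop}\label{good}
Fix $k$. With $\mu_N$-probability at least $1-e^{-N^{1/3}}$, the following hold for $j=1,2$.
\begin{itemize}
\item[\rm(a)] $\|p(\rho)\|\leq(1+N^{-1/40})\|p(\lambda)\|$ for all $p\in M_k(\C)\otimes\C[\Gamma_j]$ of degree at most $\sqrt{\log N}$.
\item[\rm(b)] $|\<\rho(w)e,e'\>|\leq N^{-1/300}$ for all unit eigenvectors $e,e'$ of $\rho(c)$ and all $w\in\Gamma_j\setminus\Gamma_0$ with $|w|\leq\sqrt{\log N}$.
\end{itemize}
\end{prop}

\pf Let $p$ be supported on a subtree $\CT$ of $\Gamma_j$ with $|\CT|\leq N^{1/32}$, and suppose first that $\sum_w\|p_w\|\leq1$. Take $Q$ from Lemma~\ref{lin} with $K=N^{1/8}$ and $\beta=\|p(\lambda)\|+|\CT|/K$. Apply Theorem~\ref{cgh} to $4rK+3-Q$ with $\eps=N^{-1/4}$, and then apply Lemma~\ref{measure}(i). Outside an event of probability $e^{-N^{2/5}}$, we get $Q(\rho)\geq-CN^{-1/8}$. Lemma~\ref{lin}(iii) then gives $\|p(\rho)\|\leq\|p(\lambda)\|+N^{-1/16}$. By scaling, for each $p$ supported on $\CT$ with $\sum_w\|p_w\|\leq N^{1/32}$,
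\begin{equation}\label{single}
P\big(\|p(\rho)\|>\|p(\lambda)\|+N^{-1/32}\big)\leq e^{-N^{2/5}}.
\end{equation}

The ball of radius $\sqrt{\log N}$ in $\Gamma_j$ has $N^{o(1)}$ elements, and $\|p_w\|\leq\|p(\lambda)\|$ for every $w$. The polynomials supported on this ball with $\|p(\lambda)\|\leq1$ therefore have a $1/N$-net of cardinality $\exp(N^{o(1)})$. A union bound in (\ref{single}) gives (a).

For (b), put $m=\lfloor N^{1/100}\rfloor$. Each $p_\zeta$ from Lemma~\ref{powers} is supported on a subtree with at most $1+m(2m\ell+|w|)\leq N^{1/32}$ elements. Apply (\ref{single}) for all $w$ in question and all $m^2$-th roots of unity $\zeta$. Passing from an arbitrary $\zeta$ to the nearest root changes $p_\zeta(\rho)$ by at most $\pi/m$. Hence $\|p_\zeta(\rho)\|\leq N^{-1/300}$ for all $|\zeta|=1$. For a suitable ratio $\zeta$ of the eigenvalues of $e$ and $e'$, we have $\<p_\zeta(\rho)e,e'\>=\<\rho(w)e,e'\>$. \qed

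\section{The spectrum of $s_1(\rho_N)+s_2(\rho_N)$.}

\begin{thm}\label{spectrum}
Let $s_j\in M_k(\C)\otimes\C[\Gamma_j]$, $j=1,2$, be self-adjoint with $s_1(\lambda)+s_2(\lambda)\geq0$. For every $\eps>0$, almost surely,
\[
s_1(\rho_N)+s_2(\rho_N)\geq-2\eps
\]
for all large $N$.
\end{thm}

\pf Apply Lemma~\ref{double} to the group von Neumann algebras $\CN_j=L(\Gamma_j)$, $j=0,1,2$, inside $L(\Gamma)$. Write $h=a+v$, where $a\in\CD$ and $v\in\CE$ are the two summands of (\ref{h}). Let $\omega,G,B,x,t$ and $\kappa$ be given by Theorem~\ref{master}. We transfer these objects to finite $N$ and verify the hypotheses of Theorem~B.

\medskip
{\it Step 1: approximation by polynomials.} Let $\CR$ be the set of bounded families $(z(\eta))_{\eta\in[0,1]}$ in $M_{2k}(\C)\otimes L(\Gamma)$ with the following property. For some $C$, all $L\geq2$ and all $\eta$, there is a polynomial $z_L$ of degree at most $L^C$ with $\|z-z_L\|\leq e^{-L}$.

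The set $\CR$ is a $*$-algebra. It is stable under the expectations onto $\CD$, $\CE$ and $\CB$, because these only delete terms from a polynomial. By the Neumann series, it contains the inverse of each of its elements that is uniformly positive definite. The formulas in Theorem~\ref{master} and its proof thus show that $\omega,G,B,x,t\in\CR$.

In particular, $\omega,G,B$ and $t$ are continuous matrix-valued functions on the unit circle, which is the spectrum of $\lambda(c)$. The relations of Theorem~\ref{master} in $\CE$ therefore hold at every point of the circle.

If $z\in\CD$ or $z\in\CB$, we choose $z_L$ in the same algebra. Its words also have length $O(L^C)$ in the generators of $\Gamma_j$. To see this, give each generator of $\Gamma_j$ the weight $1/|c_j|$. By the normal form theorem, a word with several syllables that represents an element of $\Gamma_j$ has a syllable in $\Gamma_0$. Rewriting that syllable in the other factor lowers the number of syllables and does not increase the total weight. A single remaining syllable in the wrong factor lies in $\Gamma_0$ and is rewritten in the same way.

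\medskip
{\it Step 2: evaluation at $\rho$.} Fix a representation $\rho$ that satisfies (a) and (b) of Proposition~\ref{good}, and for which $\Theta=\rho(c)$ is regular. Let $D$ be uniform in the maximal torus containing $\Theta$. This torus is diagonal in some orthonormal basis $(e_l)$. Let $d_l$ denote the eigenvalues of $D$.

For $U(N)$, the $d_l$ are independent and uniform on the circle. For $Sp(N)$ and $SO(N)$, they form independent conjugate pairs. For $SO(N)$ with $N$ odd there is also a single eigenvalue $1$. In that case we multiply $D$ by an independent uniform sign, which does not affect $\rho^D$.

In every case the basis splits into $n$ groups of one or two vectors, with $N/2\leq n\leq N$. The eigenvalues in different groups are independent, and $\E\{d_l\}=0$. Let $\CH_i$ be the tensor product of $\C^{2k}$ with the span of the $i$-th group.

Put $L=(\log\log N)^6$. For $z\in\CR$ with values in $\CD$, let $z^\rho=z_L(\rho)$. Write $\approx$ for equality up to $O(e^{-L})$ in norm, uniformly in $\eta$. The degrees involved are $o(\sqrt{\log N})$. Applying (a) to the two corners of $\CD$ gives
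\begin{equation}\label{hom}
(z+z')^\rho\approx z^\rho+z'^\rho,\qquad(zz')^\rho\approx z^\rho z'^\rho,\qquad\|z^\rho\|\leq\|z\|+O(e^{-L}).
\end{equation}
For $z$ with values in $\CB$, we have $z^\rho\approx z(\Theta)$. The polynomial $z_L-E(z_L)$ has $N^{o(1)}$ terms, with bounded coefficients and with words outside $\Gamma_0$. Hence (b) gives
\begin{equation}\label{entries}
(z^\rho)_{ij}\approx\big(E(z)(\Theta)\big)_{ij}\qquad\text{for all }i,j.
\end{equation}

\medskip
{\it Step 3: the hypotheses of Theorem B.} Put
\[
A=a(\rho),\qquad V=\begin{pmatrix}0&-\sigma\otimes D\\-\sigma\otimes D^*&0\end{pmatrix},
\]
and use the diagonal operators $\omega(\Theta)$, $G(\Theta)$ and $B(\Theta)$.

By (\ref{hom}), applied to $\kappa^{-1}-(a+\omega)$, the operator $A+\omega(\Theta)$ lies between $\kappa/2$ and $2/\kappa$. Since $(a+\omega)(G+x)=1$, we also get $X\approx x^\rho$. As $E(x)=0$, (\ref{entries}) now gives (B4).

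On $\C^{2k}\otimes e_l$, the operators $G^{-1}+W$ and $T$ of Theorem~B are obtained from their counterparts in $\CE$ in two steps. We evaluate at the eigenvalue of $\Theta$, and we conjugate by $d_l\oplus1$. This proves the remaining bounds in (B1), and the monotonicity follows from $B\geq1$.

The conjugation commutes with the values of elements of $\CB$. Since $\E\{d_l\}=0$, averaging it over $d_l$ gives the expectation $E$. So the first relation in (\ref{meq}) gives (B2). By (\ref{hom}) and (\ref{entries}), $\diag(XB(\Theta)X)\approx E(xBx)(\Theta)$. The second relation in (\ref{meq}) therefore gives
\[
\E\{T\,\diag(XB(\Theta)X)\,T\}\leq B(\Theta)-\tfrac12\leq(1-\kappa/2)B(\Theta).
\]
Thus Theorem~B applies, with constants $\kappa/2$ and $4k$.

\medskip
{\it Step 4: conclusion.} With probability at least $1-n^{-2}$ over $D$, we have $A+V\geq-2/\log n$. Conjugation by $1\oplus D$ takes $A+V$ to $h(\rho^D)$. Testing $h(\rho^D)$ on vectors of the form $(\xi,\xi)$ gives
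\[
s_1(\rho^D)+s_2(\rho^D)+\eps\geq-\frac4{\log n}.
\]
Now let $\rho$ have law $\mu_N$. By Lemma~\ref{measure}(ii), $\rho^D$ has the same law as $\rho_N$. By Proposition~\ref{good}, the asserted inequality therefore fails with probability at most $4N^{-2}+e^{-N^{1/3}}$ for large $N$. The Borel--Cantelli lemma completes the proof. \qed

\section{Almost sure convergence of norms and mixed moments.}

\pf[Proof of Theorem A.] Assume first that $\GG_N\neq SU(N)$. Every pencil in the generators of $\Gamma$ has the form $s_1+s_2$. Normalize $p$ so that $\sum_w\|p_w\|\leq1$. Apply Theorem~\ref{spectrum} to the pencil of Lemma~\ref{lin} with $\beta=\|p(\lambda)\|+|\CT|/K$. Letting $\eps\to0$ and then $K\to\infty$, we get
\begin{equation}\label{upper}
\limsup_{N\to\infty}\|p(\rho_N)\|\leq\|p(\lambda)\|
\end{equation}
almost surely. By separability, a single null set serves for all $k$ and $p$.

Fix an outcome for which (\ref{upper}) holds. The algebra $C^*_{\rm red}(\Gamma)$ is simple and has a unique tracial state \cite{dH}. Along any subsequence, $\limsup\|p(\rho_N)\|$ extends by (\ref{upper}) to a non-zero $C^*$-seminorm on $M_k(\C)\otimes C^*_{\rm red}(\Gamma)$. By simplicity, this seminorm is the norm. Hence $\|p(\rho_N)\|\to\|p(\lambda)\|$. Similarly, every limit point of $\tr\circ\rho_N$ extends to a tracial state on $C^*_{\rm red}(\Gamma)$, and so it equals $\tau$.

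Now let $\GG_N=SU(N)$, and let $\chi_N$ be an independent uniformly distributed character of $\Gamma$. Scalars do not change commutators, so $\chi_N\rho_N$ has the law $\mu_N$ for $U(N)$. For a character $\chi$, put $p^\chi=\sum_w\overline{\chi(w)}\,p_w\otimes w$. Then
\[
p(\rho_N)=p^{\chi_N}(\chi_N\rho_N),\qquad\|p^\chi(\lambda)\|=\|p(\lambda)\|.
\]
The polynomials $p^\chi$ form a compact subset of a finite-dimensional space, so the convergence already proved is uniform on this set. The convergence of traces follows as before. \qed

\pf[Proof of the Corollary.] Let $\mathcal P$ be a relatively compact fundamental domain for $\Gamma$ in the hyperbolic plane $\mathbb H$. Let $H(z,z')$ be the heat kernel of $\mathbb H$ at time $1$, and let $k_w$ be the operator on $L^2(\mathcal P)$ with kernel $H(z,wz')$. For any unitary representation $\rho$, the heat operator $e^{-\Delta_\rho}$ of the associated flat bundle is unitarily equivalent to $\sum_wk_w\otimes\rho(w)$.

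The operators $k_w$ are compact. The Gaussian decay of $H$ gives $\sum_w\|k_w\|<\infty$. The sum can therefore be approximated in norm, uniformly in $\rho$, by polynomials with matrix coefficients. By Theorem~A,
\[
\|e^{-\Delta_{\rho_N}}\|\longrightarrow\|e^{-\Delta_\lambda}\|=\|e^{-\Delta_{\mathbb H}}\|=e^{-1/4}
\]
almost surely. \qed

\section{The case of independent diagonal matrices.}

\pf[Proof of Theorem C.] Let $s_1$ and $s_2$ be continuous self-adjoint $M_k(\C)$-valued functions with $s_1(d)+s_2(d')\geq0$. Apply Lemma~\ref{double} with $\CN_0=\C$, where $\CN_1$ and $\CN_2$ are generated by $d$ and $d'$.

This time the roles of the two summands of (\ref{h}) are exchanged. In Theorem~\ref{master} we take $a\in\CE=M_{2k}(\C)$ to be the off-diagonal summand, and $v\in\CD$ to be the diagonal one. Define a representation of $\CE$ by
\[
\pi\begin{pmatrix}z_{11}&z_{12}\\z_{21}&z_{22}\end{pmatrix}=\begin{pmatrix}z_{11}\otimes1&z_{12}\otimes F_N\\z_{21}\otimes F_N^*&z_{22}\otimes1\end{pmatrix}.
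\]
Put $A=\pi(a)$ and $V=(s_1(D_N)+\eps+\sigma)\oplus(s_2(D_N')+\sigma)$, with the $N$ blocks $\C^{2k}\otimes e_i$. Use the diagonal operators $\pi(\omega)$, $\pi(G)$ and $\pi(B)$.

Then $X=\pi(x)$. Since $x$ is off-diagonal, the assumption on $F_N$ gives (B4). Moreover, $xBx\in\CB$, and on $\CD$ the expectation $E$ is integration against $\nu$ and $\nu'$. Hence Theorem~\ref{master} gives (B1)--(B3). As in Step~4 of Section~6, Theorem~B shows that almost surely
\[
s_1(D_N)+s_2(F_ND_N'F_N^*)\geq-2\eps
\]
for all large $N$.

Choose $\delta>0$ so small that $\xi\mapsto e^{i\delta\xi}$ is injective on the supports of $\nu$ and $\nu'$. Lemma~\ref{lin}, applied to the unitaries $e^{i\delta d}$ and $e^{i\delta d'}$, and uniform approximation then give
\[
\limsup_{N\to\infty}\|p(D_N,F_ND_N'F_N^*)\|\leq\|p(d,d')\|.
\]

For the reverse inequality it suffices, by faithfulness of the trace, to prove almost sure convergence of the mixed moments. For $D_N$ and $D_N'$ separately, this follows from Hoeffding's inequality. Let $f_r$ and $f_r'$ be polynomials with mean zero under $\nu$ and $\nu'$, respectively. By Lemma~\ref{words} and Markov's inequality, the diagonal entries of
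\[
F_Nf_1'(D_N')F_N^*\,f_2(D_N)\,F_N\cdots f_m(D_N)\,F_Nf_m'(D_N')F_N^*
\]
tend to zero uniformly, almost surely. So does the normalized trace of this product multiplied by $f_1(D_N)$. By cyclicity of the trace and induction on the length, this is asymptotic freeness. \qed

For example, keep each row of a Fourier or normalized Hadamard matrix with probability $\alpha$ and each column with probability $\beta$, all independently, where $\alpha+\beta\leq1$ and $\alpha,\beta>0$. Theorem~C shows that the norm of the resulting submatrix converges almost surely to $\sqrt{\alpha(1-\beta)}+\sqrt{\beta(1-\alpha)}$, the norm of the product of two free projections with traces $\alpha$ and $\beta$.

\end{document}
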